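\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newenvironment{pf}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cd}{\mathrm{cd}}

\begin{document}

\title{Relaxed box posets and multicolored \\ subgraphs of Kneser graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The topology of graph complexes forces a \emph{balanced} multicolored complete bipartite subgraph in every proper coloring of a Kneser graph. We show that all the unbalanced ones are forced as well. If $\cF$ is a set system and $l+m$ is its $2$-colorability defect, then every proper coloring of $KG(\cF)$, with any number of colors, contains a multicolored $K_{l,m}$. This was known for $|l-m|\leq 1$ and for colorings with exactly $l+m$ colors. It fails for Schrijver graphs, so it cannot be read off from the $\Z_2$-index of a graph complex. We deduce it from a sharp splitting theorem for colorings of two different set systems (Theorem~\ref{thm_split}). The tools are relaxed box posets (Definition~\ref{def_V}) and a form of Dold's theorem for maps which are only approximately chain maps. Among the applications is a proof that the local chromatic number of the Kneser hypergraph $KG^p(n,k)$ equals its chromatic number for every prime $p$.
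\end{abstract}

\section*{Introduction}

Lov\'asz \cite{Lovasz} proved that the Kneser graph $KG(n,k)$ has chromatic number $t=n-2k+2$ by studying a complex associated to the graph. Dol'nikov \cite{Dolnikov} extended the lower bound to the Kneser graph $KG(\cF)$ of an arbitrary set system, with $t$ replaced by the colorability defect $\cd_2(\cF)$. The many graph complexes used for such bounds were compared in \cite{MatZieg}, and \v Zivaljevi\'c \cite{Ziv} showed that, up to suspension, they represent a single $\Z_2$-homotopy type. It is natural to ask what else topology says about a coloring, and whether all of it is recorded in that homotopy type.

Call a subgraph \emph{multicolored} if its vertices have distinct colors. Ky Fan \cite{Fan} found a multicolored $K_{\lceil t/2\rceil,\lfloor t/2\rfloor}$ in every proper coloring of $KG(n,k)$. Simonyi and Tardos \cite{ST1} extended this to all graphs whose box complex has large enough coindex, including $KG(\cF)$ with $t=\cd_2(\cF)$. For colorings with exactly $t$ colors much more is known: there is a multicolored $K_{l,m}$ whenever $l+m=t$ \cite{ST2}, and $KG(n,k)$ contains the still more rigid configuration found by Chen \cite{Chen}. One additional color can destroy all this. For odd $t$, large $t$-chromatic Schrijver graphs have $(t+1)$-colorings in which no neighborhood contains more than $\lceil t/2\rceil$ colors \cite{ST1}. For Kneser graphs the literature leaves even the case of a star $K_{1,t-1}$ open. This case amounts to determining the local chromatic number \cite{EFHKRS}, which was known to be at least $\max\{\lceil t/2\rceil+1,\,n-3k+3\}$, and to equal $t$ if $k\leq 3$ or $t\leq 4$, see \cite{AH,ST1,STV}.

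We prove that \emph{every proper coloring of $KG(\cF)$ contains a multicolored $K_{l,m}$ for all $l,m\geq 1$ with $l+m=\cd_2(\cF)$} (Corollary~\ref{cor_Klm}). Thus the two restrictions above, on the shape of the subgraph and on the number of colors, can be dropped at the same time. The underlying result (Section~\ref{sec_split}) concerns two unrelated colorings of two set systems. It splits the ground set so that the first coloring has a prescribed number of colors on one side and the second on the other. The method also gives a partial analogue of Chen's theorem for arbitrary colorings and all primes (Section~\ref{sec_overlap}). This determines the local chromatic number of Kneser hypergraphs of prime uniformity, for which Meunier \cite{Meunier} had obtained a lower bound (Section~\ref{sec_appl}).

Here is the idea. If the desired subgraph is missing, the sets of colors involved are small, so they span skeleta of small dimension. The deleted joins of these skeleta have about twice the dimension that a box complex can detect. We double the connectivity of the box poset by allowing the two sides to overlap (Section~\ref{sec_posets}). The price is that the sides may now share colors. However, the error caused by $r$ shared colors lives $r$ degrees lower, and it vanishes on a subposet whose connectivity is $r$ lower (Section~\ref{sec_target}). This is exactly enough to remove it (Section~\ref{sec_dold}). Deleted joins, and the division of a poset into a lower and an upper part, come from the work of van Kampen, Flores and Sarkaria, see \cite{Matousek}. The chain-level Dold theorem (Lemma~\ref{lem_dold}) is standard; it was recently used for $p=2$ in \cite{WuYang}. The new ingredients are the relaxed posets and the correction of errors one weight at a time.

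Throughout, $p$ is a prime, $\omega$ generates $\Z_p$, and chain complexes are over $\F_p$ and vanish in negative degrees. A \emph{flag} is a chain in a poset. For a finite poset $P$, $C(P)$ is the augmented chain complex of the order complex $\Delta(P)$, \emph{graded by cardinality}: flags with $d$ elements have degree $d$, and the empty flag spans degree $0$. A chain complex is \emph{$N$-acyclic} if its homology vanishes in degrees $\leq N$. So $C(P)$ is $N$-acyclic if and only if the reduced homology of $\Delta(P)$ vanishes in dimensions $<N$. For posets and order complexes see \cite{Bjorner}.

\section{Palettes and relaxed box posets}\label{sec_posets}

\begin{defn}\label{def_palette}
Let $c\geq 1$. A \emph{$(p,c)$-palette} on $[n]$ is a function $\varphi$ from subsets of $[n]$ to subsets of a finite set of colors such that
\begin{itemize}
\item[{\rm (P1)}] $D\subseteq D'$ implies $\varphi(D)\subseteq\varphi(D')$;
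\item[{\rm (P2)}] if the sets $A_g$, $g\in\Z_p$, are pairwise disjoint, then $\bigcap_g\varphi(A_g)=\varnothing$;
\item[{\rm (P3)}] if they are pairwise disjoint and cover all but at most $c-1$ points of $[n]$, then $\bigcup_g\varphi(A_g)\neq\varnothing$.
\end{itemize}
\end{defn}

\begin{exmp}\label{ex_palette}
{\rm Let $\cF$ be a family of non-empty subsets of $[n]$. The Kneser hypergraph $KG^p(\cF)$ has vertex set $\cF$, and its edges consist of $p$ pairwise disjoint members. A coloring is proper if no edge is monochromatic. The \emph{defect} $\cd_p(\cF)$ is the least number of points whose removal leaves a set that can be divided into $p$ parts, none containing a member of $\cF$. Given a proper coloring, let $\varphi(D)$ be the set of colors of the members contained in $D$. Then $\varphi$ is a $(p,c)$-palette for $1\leq c\leq\cd_p(\cF)$. If $\cF$ consists of all $k$-sets and $n\geq pk$, we write $KG^p(n,k)$, and the defect is $n-p(k-1)$. The superscript is omitted when $p=2$.}
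\end{exmp}

A palette extends to any larger ground set by $D\mapsto\varphi(D\cap[n])$. In the proofs we use such dummy points to make $n$ as large as we like.

\begin{defn}\label{def_V}
Let $G_1,\ldots,G_n$ be non-empty finite sets. Order the sequences $x=(x_1,\ldots,x_n)$ of subsets $x_i\subseteq G_i$ by inclusion, and put
\[
a(x)=|\{i\mid x_i=\varnothing\}|,\qquad b(x)=\sum_i\max\{|x_i|-1,0\}.
\]
For $a,b\geq 0$ the \emph{relaxed box poset} is $V(a,b)=\{x\mid a(x)\leq a,\ b(x)\leq b\}$.
\end{defn}

Unless stated otherwise, all $G_i$ are equal to $\Z_p$. Then $x$ is the same thing as the $p$-tuple of sets $D_g=\{i\mid g\in x_i\}$. The number $a(x)$ counts the uncovered points, and $b(x)=\sum_g|D_g|-|\bigcup_g D_g|$ is the \emph{overlap}. In particular $V(a,0)$ consists of tuples of disjoint sets, as in the usual box posets. The group $\Z_p$ acts by translation. If $n>a+b$, it fixes no element of $V(a,b)$, and so acts freely on the non-empty flags.

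\begin{prop}\label{prop_acyclic}
For any $G_1,\ldots,G_n$, the complex $C(V(a,b))$ is $(a+b)$-acyclic.
\end{prop}

\begin{pf}
In this proof we grade by ordinary dimension. Since $a(x)$ is decreasing and $b(x)$ is increasing, $V(a,b)$ is a convex subset of a Boolean lattice. Hence $\Delta(V(a,b))$ triangulates the cubical complex whose cells are the intervals $[x,y]$ with $a(x)\leq a$ and $b(y)\leq b$. Give any cell $[x,y]$ of the whole cube the type $(\alpha,\beta)=(a(x),b(y))$. Neither entry increases when we pass to a face. Let $M_\alpha$, $M_{\alpha,\beta}$ and $M_{\alpha,\leq b}$ be the subquotients of the cellular chain complex of the cube spanned by the cells of the indicated types. We claim that
\begin{itemize}
\item[(i)] $M_\alpha$ is acyclic for $\alpha\geq1$;
\item[(ii)] $M_{\alpha,\beta}$ has homology only in dimension $\alpha+\beta$.
\end{itemize}
The chain complex of the cube is a tensor product over the coordinates, and types add. By the K\"unneth formula it suffices to treat $n=1$. Then $M_1$ is spanned by the cells $[\varnothing,S]$ and is the augmented complex of the simplex on $G_1$, which gives (i). For $\beta\geq1$ the complex $M_{1,\beta}$ is concentrated in dimension $\beta+1$, while $M_{1,0}$ consists of the vertex $\varnothing$ and the edges containing it. Finally $M_{0,\beta}$ is the direct sum, over the $(\beta+1)$-sets $S$, of the complexes spanned by the cells $[S',S]$ with $S'\neq\varnothing$. Via $S'\mapsto S\setminus S'$, such a summand is the augmented complex of the boundary of the simplex on $S$, graded by cardinality, and its homology lies in dimension $\beta$. This proves (ii).

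By (ii), $M_\alpha/M_{\alpha,\leq b}$ has no homology in dimensions $\leq\alpha+b$. By (i), for $\alpha\geq1$ the complex $M_{\alpha,\leq b}$ has none in dimensions $<\alpha+b$. We may assume $a\leq n$. The chain complex of the pair $(V(n,b),V(a,b))$ is filtered with quotients $M_{\alpha,\leq b}$, $\alpha>a$, so it has no homology in dimensions $\leq a+b$. The poset $V(n,b)$ has a least element and is contractible. Thus the reduced homology of $V(a,b)$ vanishes in dimensions $<a+b$.
\end{pf}

\begin{cor}\label{cor_B}
Suppose that $a(x)\leq c-1$ and let $B(x)=\{y\in V(c-1,0)\mid y\leq x\}$. Then $C(B(x))$ is $(c-1-a(x))$-acyclic.
\end{cor}

\begin{pf}
$B(x)$ is the poset $V(c-1-a(x),0)$ built from those sets $x_i$ which are non-empty.
\end{pf}

\section{Dold's theorem and approximate chain maps}\label{sec_dold}

In this section all complexes consist of $\F_p[\Z_p]$-modules, and all maps are equivariant.

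\begin{lemma}\label{lem_dold}
Let $X$ and $Y$ be complexes with $X_0=Y_0=\F_p$. Suppose that $X$ is $N$-acyclic, $N\geq0$, and that $Y$ is free in positive degrees. Then a chain map $X\rightarrow Y$ which is the identity in degree $0$ is non-zero in degree $N+1$.
\end{lemma}

\begin{pf}
Put $\nu_d=1-\omega$ for odd $d$ and $\nu_d=1+\omega+\cdots+\omega^{p-1}$ for even $d$. Then $\nu_d\nu_{d+1}=0$, and $\ker\nu_d=\mathrm{im}\,\nu_{d+1}$ on free modules. By acyclicity there are $x_d\in X_d$ with $\partial x_1=1$ and $\partial x_{d+1}=\nu_dx_d$ for $1\leq d\leq N$. Let $y_d$ be their images and suppose that $y_{N+1}=0$. Starting from $z_{N+2}=z_{N+1}=0$, we find $z_d\in Y_d$ with $y_d=\nu_{d+1}z_d+\partial z_{d+1}$ for $d=N,\ldots,1$. This is possible because
\[
\nu_d(y_d-\partial z_{d+1})=\partial(y_{d+1}-\nu_{d+2}z_{d+1})=\partial\partial z_{d+2}=0 .
\]
Now $1=\partial y_1=\nu_2\,\partial z_1=p\,\partial z_1=0$, a contradiction.
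\end{pf}

\medskip
For a degree-preserving linear map $F$ between complexes, we call $\partial F-F\partial$ the \emph{error} of $F$.

\begin{lemma}\label{lem_correct}
Let $K=\bigoplus_w K^w$ be a decomposition of a complex into graded submodules, indexed by a finite poset of weights, such that $\partial K^w\subseteq\bigoplus_{w'\geq w}K^{w'}$. Let $X^w$ be subcomplexes of a complex $X$, with $X^{w'}\subseteq X^w$ for $w'\geq w$, and let $F:X\rightarrow K$ be linear and degree-preserving. Suppose that for each $w$ there is an integer $N_w$ such that
\begin{itemize}
\item[{\rm (a)}] $K^w$ vanishes in degrees $>N_w$;
\item[{\rm (b)}] $X/X^w$ is free and $(N_w+1)$-acyclic;
\item[{\rm (c)}] the $K^w$-component of the error of $F$ vanishes on $X^w$.
\end{itemize}
Then there is a chain map $X\rightarrow K$ which agrees with $F$ on $\bigcap_wX^w$.
\end{lemma}

\begin{pf}
We treat the weights in the order of a linear extension. Suppose that the components of the error in all weights before $w$ vanish identically, and let $\Theta$ be its $K^w$-component. Let $\delta$ be the component of $\partial$ from $K^w$ to itself. The identity $\partial(\partial F-F\partial)+(\partial F-F\partial)\partial=0$ gives $\delta\Theta=-\Theta\partial$. By (c), $\Theta$ is defined on $L=X/X^w$.

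By (b) there are maps $s:L_d\rightarrow L_{d+1}$, $d\leq N_w+1$, with $\partial s+s\partial=1$ in these degrees. They are constructed on free generators by induction on $d$. Let $H:L\rightarrow K^w$ be $\Theta s$ in degrees $\leq N_w+1$ and zero in higher degrees. Then
\[
\delta H-H\partial=-\Theta(\partial s+s\partial)=-\Theta
\]
in degrees $\leq N_w+1$. In higher degrees both $\delta H-H\partial$ and $\Theta$ vanish by (a).

Replace $F$ by $F+H$. The $K^w$-component of the error is now zero. The only other components that change have weights $w'>w$, and they do not change on $X^w\supseteq X^{w'}$. So (c) still holds, and we proceed to the next weight.
\end{pf}

\section{A complex which records shared colors}\label{sec_target}

For $S\subseteq\Z_p$ let $\Lambda(S)$ be the augmented chain complex of the full simplex on $S$, graded by cardinality. It is acyclic unless $S=\varnothing$. The top generator $e$ of $\Lambda(\Z_p)$ is fixed by $\Z_p$. Let $\Sigma\subset\Lambda(\Z_p)$ be the sum of the $\Lambda(S)$ over the proper subsets $S$.

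Define a complex $E=\Lambda(\Z_p)\oplus\F_p\eta$, where $\eta$ is a new invariant generator of degree $p-1$. The differential is the old differential $\partial_\Lambda$ on $\Sigma$, and
\[
\partial e=\partial_\Lambda e-\eta,\qquad\partial\eta=0 .
\]
There is an equivariant chain map $\pi:E\rightarrow\Sigma$ which is the identity on $\Sigma$, with $\pi(e)=0$ and $\pi(\eta)=\partial_\Lambda e$. Put $E(S)=\Lambda(S)$ for proper subsets $S$, and $E(\Z_p)=E$.

\begin{defn}\label{def_T}
Given a finite set of colors, let $T=\bigotimes_jE$, with one factor for each color $j$. The \emph{weight} of a basis tensor is the number of its factors equal to $\eta$, and $T^{>r}$ is the subcomplex spanned by the tensors of weight $>r$. For a tuple $\sigma=(\sigma_g)_{g\in\Z_p}$ of sets of colors, put
\[
T(\sigma)=\bigotimes_jE(\{g\mid j\in\sigma_g\})\subseteq T .
\]
Finally, $T_h$ is the sum of the subcomplexes $T(\sigma)$ with $|\sigma_g|\leq h$ for all $g$.
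\end{defn}

The differential does not lower weights. The subcomplex $T(\sigma)$ increases with $\sigma$, and $\omega T(\sigma)=T(\omega\sigma)$. The map $\pi$ induces an equivariant chain map from $T$ to $\bigotimes_j\Sigma$, also denoted $\pi$. The latter complex is free in positive degrees, because $\Z_p$ acts freely on its non-empty proper subsets.

\begin{lemma}\label{lem_T}
{\rm (i)} The weights occurring in $T_h$ are at most $h$, and a tensor of weight $r$ in $T_h$ has degree at most $ph-r$.

{\rm (ii)} The complex $T(\sigma)/(T(\sigma)\cap T^{>r})$ has no homology in degrees $>(p-1)r$.

{\rm (iii)} If $\bigcap_g\sigma_g=\varnothing\neq\bigcup_g\sigma_g$, then $T(\sigma)$ is acyclic.
\end{lemma}

\begin{pf}
Put $S_j=\{g\mid j\in\sigma_g\}$. The factor of color $j$ in a basis tensor of $T(\sigma)$ has degree at most $|S_j|$. It can be $\eta$ only if $S_j=\Z_p$, and then its degree is $|S_j|-1$. Since $\sum_j|S_j|=\sum_g|\sigma_g|$, (i) follows.

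For (ii), filter by weight. The associated graded complex is the direct sum, over the sets $\rho\subseteq\bigcap_g\sigma_g$ with $|\rho|\leq r$, of the complexes $\bigotimes_{j\notin\rho}\Lambda(S_j)$ shifted up by $(p-1)|\rho|$. Such a summand is acyclic unless all these $S_j$ are empty, in which case it is concentrated in degree $(p-1)|\rho|$. In (iii), $T(\sigma)=\bigotimes_j\Lambda(S_j)$ has an acyclic factor.
\end{pf}

\medskip
The next proposition is the only place where the axioms (P2) and (P3) are used. For a palette $\varphi$ and a tuple $x=(D_g)$, write $T[x]=T((\varphi(D_g))_g)$. By (P1), $T[x]$ increases with $x$.

\begin{prop}\label{prop_approx}
Let $\varphi$ be a $(p,c)$-palette on $[n]$, and let $b\geq0$ and $n>c-1+b$. There is an equivariant, degree-preserving linear map $f:C(V(c-1,b))\rightarrow T$ with the following properties.
\begin{itemize}
\item[{\rm (1)}] $f(\varnothing)=1$, and $f(\gamma)\in T[\max\gamma]$ for each non-empty flag $\gamma$.
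\item[{\rm (2)}] If $0\leq(p-1)r\leq c-1$, then the error of $f$ maps $C(V(c-1-(p-1)r,\,b))$ into $T^{>r}$.
\end{itemize}
\end{prop}

\begin{pf}
Each map below is defined by induction on the size of a flag. We choose its value on one flag in each orbit and extend equivariantly, which is possible since the action on non-empty flags is free.

\emph{Disjoint tuples.} For $y\in V(c-1,0)$ the complex $T[y]$ is acyclic, by (P2), (P3) and Lemma~\ref{lem_T}(iii). Hence there is an equivariant chain map $u:C(V(c-1,0))\rightarrow T$ with $u(\varnothing)=1$ and $u(\gamma)\in T[\max\gamma]$.

\emph{Short flags.} For a flag $\gamma$ in $V(c-1,b)$, let $a(\gamma)$ be the largest value of $a$ on $\gamma$, with $a(\varnothing)=0$. Call $\gamma$ \emph{short} if $|\gamma|+a(\gamma)\leq c$. The short flags span a subcomplex, which contains all flags of size at most $1$. We construct an equivariant chain map $v$ from this subcomplex to $C(V(c-1,0))$, with $v(\varnothing)=\varnothing$ and $v(\gamma)\in C(B(\max\gamma))$. If $v$ is defined on the proper subflags of $\gamma$, then $v(\partial\gamma)$ is a cycle in $C(B(\max\gamma))$ of degree
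\[
|\gamma|-1\leq c-1-a(\gamma)\leq c-1-a(\max\gamma).
\]
By Corollary~\ref{cor_B} it is the boundary of some chain $v(\gamma)$. On short flags put $f=u\circ v$. There (1) holds and the error is zero.

\emph{The remaining flags.} Let $r(\gamma)=\lfloor(c-1-a(\gamma))/(p-1)\rfloor$. Property (2) says that the error of $f$ on each $\gamma$ lies in $T^{>r(\gamma)}$. Suppose that $\gamma$ is not short and that $f$ has been defined, subject to (1) and (2), on its proper subflags $\gamma'$. Since $r(\gamma')\geq r(\gamma)$, the chain $f(\partial\gamma)\in T[\max\gamma]$ is a cycle modulo $T^{>r(\gamma)}$. Its degree is
\[
|\gamma|-1\geq c-a(\gamma)>(p-1)r(\gamma).
\]
By Lemma~\ref{lem_T}(ii) there is $f(\gamma)\in T[\max\gamma]$, of degree $|\gamma|$, such that $\partial f(\gamma)\equiv f(\partial\gamma)$ modulo $T^{>r(\gamma)}$.
\end{pf}

\section{The splitting theorem}\label{sec_split}

\begin{thm}\label{thm_split}
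Let $\varphi$ be a $(2,c)$-palette and $\varphi'$ a $(2,c')$-palette on $[n]$. Suppose that
\[
1\leq m\leq c,\qquad 1\leq l\leq c',\qquad 2(l+m)\leq c+c'+1 .
\]
Then there is a set $D\subseteq[n]$ with $|\varphi(D)|\geq m$ and $|\varphi'([n]\setminus D)|\geq l$.
\end{thm}

\begin{pf}
By adding dummy points we may assume that $n>c+c'-2$. Call a set $D$ \emph{low} if $|\varphi(D)|\leq m-1$, and \emph{high} otherwise. Subsets of low sets are low. Suppose that the theorem fails, so that
\begin{equation}\label{eq_high}
|\varphi'([n]\setminus D)|\leq l-1\quad\mbox{for every high set }D .
\end{equation}

Let $W=V(c-1,c'-1)$. Complementing both members of a pair is an equivariant, order-reversing map $x\mapsto\bar x$ which interchanges $a(x)$ and $b(x)$. It carries $W$ onto $V(c'-1,c-1)$. Proposition~\ref{prop_approx} gives a map $f:C(W)\rightarrow T$ for $\varphi$, and a map $f':C(V(c'-1,c-1))\rightarrow T'$ for $\varphi'$.

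Let $W_-$, $W_0$ and $W_+$ consist of the pairs in $W$ with no high member, exactly one high member, and two high members, respectively. A flag in $W$ is a concatenation $\gamma=\gamma_-\gamma_0\gamma_+$ of flags in these three subposets, and $\gamma\mapsto\gamma_-\otimes\gamma_0\otimes\gamma_+$ is a chain map. Let $J=C(P)$, where $P$ is the poset of non-empty proper subsets of $\Z_2$. The order-preserving map $x\mapsto\{g\mid D_g\mbox{ is high}\}$ induces an equivariant chain map $f_0:C(W_0)\rightarrow J$. Define
\[
F(\gamma)=f(\gamma_-)\otimes f_0(\gamma_0)\otimes f'(\bar\gamma_+).
\]
By Proposition~\ref{prop_approx}(1) and (\ref{eq_high}), this equivariant map takes values in
\[
K=T_{m-1}\otimes J\otimes T'_{l-1}.
\]

Decompose $K$ according to the weights $(r,s)$ of the first and the last factor. Here $0\leq r\leq m-1\leq c-1$ and $0\leq s\leq l-1\leq c'-1$. Put
\[
X=C(W),\qquad X^{r,s}=C(V(c-1-r,\,c'-1-s)),\qquad N_{r,s}=c+c'-2-r-s .
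\]
We check the three conditions of Lemma~\ref{lem_correct}.

(a) The complex $J$ lives in degrees $0$ and $1$. By Lemma~\ref{lem_T}(i), the degrees in $K^{r,s}$ are at most
\[
\big(2(m-1)-r\big)+1+\big(2(l-1)-s\big)=2(l+m)-3-r-s\leq N_{r,s}.
\]

(b) The quotient $X/X^{r,s}$ is spanned by non-empty flags, so it is free. It is zero for $(r,s)=(0,0)$. Otherwise $N_{r,s}+1\leq N_{0,0}$. By Proposition~\ref{prop_acyclic}, $X$ is then $(N_{r,s}+1)$-acyclic and $X^{r,s}$ is $N_{r,s}$-acyclic, so the quotient is $(N_{r,s}+1)$-acyclic.

(c) The error of $F$ on $\gamma$ is a sum of two tensors. One has as its first factor the error of $f$ on $\gamma_-$. The other has as its last factor the error of $f'$ on $\bar\gamma_+$. If $\gamma$ lies in $V(c-1-r,c'-1-s)$, then by Proposition~\ref{prop_approx}(2) the first of these errors has only terms of weight $>r$, and the second only terms of weight $>s$. So neither tensor has a component in $K^{r,s}$.

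Lemma~\ref{lem_correct} yields an equivariant chain map $X\rightarrow K$ sending the empty flag to $1$. Compose it with $\pi\otimes1\otimes\pi$. The result is a map to a complex which is free in positive degrees. It vanishes in degree $N_{0,0}+1$, because $K$ does. Since $X$ is $N_{0,0}$-acyclic, this contradicts Lemma~\ref{lem_dold}.
\end{pf}

\section{Sets with small overlap}\label{sec_overlap}

For odd primes the symmetry of complementation is not available, but one half of the argument remains.

\begin{thm}\label{thm_overlap}
Let $\varphi$ be a $(p,c)$-palette on $[n]$, and let $L=\lceil c/(p-1)\rceil$. There are sets $D_g\subseteq[n]$, $g\in\Z_p$, with overlap at most $(p-1)L$, such that $|\varphi(D_g)|\geq L$ for every $g$.
\end{thm}

\begin{pf}
Put $h=L-1$ and $b=(p-1)L$, so that $(p-1)h\leq c-1$. Removing dummy points does not increase the overlap, so we may assume that $n>c-1+b$. Call $D$ high if $|\varphi(D)|>h$. Suppose that no tuple in $W=V(c-1,b)$ consists only of high sets. Then every flag in $W$ is a concatenation $\gamma_-\gamma_0$, where the tuples in $\gamma_-$ have no high member and those in $\gamma_0$ have between $1$ and $p-1$.

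Let $J=C(P)$, where $P$ is the poset of non-empty proper subsets of $\Z_p$. This complex is free in positive degrees and vanishes in degrees $>p-1$. As before, let $f_0$ be induced by $x\mapsto\{g\mid D_g\mbox{ is high}\}$. With $f$ from Proposition~\ref{prop_approx}, put
\[
F(\gamma)=f(\gamma_-)\otimes f_0(\gamma_0)\in K=T_h\otimes J .
\]
For $0\leq r\leq h$ let $X^r=C(V(c-1-(p-1)r,\,b))$ and $N_r=c-1-(p-1)r+b$. By Lemma~\ref{lem_T}(i), the degrees in the weight $r$ part of $K$ are at most $ph-r+p-1$. This is at most $N_r$, since
\[
ph+(p-2)r+p-1\leq2(p-1)h+p-1=(p-1)h+b\leq c-1+b .
\]
So condition (a) of Lemma~\ref{lem_correct} holds for $X=C(W)$. Condition (b) follows from Proposition~\ref{prop_acyclic} exactly as in the previous proof, and (c) follows from Proposition~\ref{prop_approx}(2). We obtain an equivariant chain map $X\rightarrow K$ sending the empty flag to $1$. Its composition with $\pi\otimes1$ vanishes in degree $N_0+1$, while $X$ is $N_0$-acyclic. This contradicts Lemma~\ref{lem_dold}.
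\end{pf}

\begin{rem}
{\rm Take $p=2$ and $c=\cd_2(\cF)\geq1$. The theorem says that in any proper coloring of $KG(\cF)$ there are two sets, meeting in at most $c$ points, each of which contains members of at least $c$ colors. For colorings of $KG(n,k)$ with exactly $c$ colors this follows from Chen's theorem \cite{Chen}, which gives more precise information in that case. For $c=1$ one recovers the classical fact that a family which is not $2$-colorable has two members, possibly equal, meeting in at most one point.}
\end{rem}

\section{Applications to Kneser graphs and hypergraphs}\label{sec_appl}

\begin{cor}\label{cor_Klm}
Let $\cF$ be a family of non-empty subsets of $[n]$, and let $l,m\geq1$ satisfy $l+m\leq\cd_2(\cF)$. Every proper coloring of $KG(\cF)$, with any number of colors, contains a multicolored $K_{l,m}$. In particular, every proper coloring of $KG(n,k)$ contains a multicolored $K_{l,m}$ whenever $l+m\leq n-2k+2$.
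\end{cor}

\begin{pf}
Apply Theorem~\ref{thm_split} with $c=c'=\cd_2(\cF)$, taking for both $\varphi$ and $\varphi'$ the palette of Example~\ref{ex_palette}. Choose $m$ members of distinct colors inside $D$, and $l$ members of distinct colors inside its complement. They span a complete bipartite subgraph. Its two sides have no color in common because the coloring is proper.
\end{pf}

\medskip
Since $KG(n,k)$ can be colored with $n-2k+2$ colors, this determines exactly which complete bipartite graphs occur multicolored in all of its proper colorings. Theorem~\ref{thm_split} is also sharp for two different uniformities.

\begin{cor}\label{cor_two}
Let $n\geq2k$ and $n\geq 2k'$, and let $KG(n,k)$ and $KG(n,k')$ be properly colored. Suppose that $1\leq m\leq n-2k+2$, $1\leq l\leq n-2k'+2$ and
\[
l+m\leq n-k-k'+2 .
\]
Then there are $m$ differently colored $k$-sets and $l$ differently colored $k'$-sets such that each of the former is disjoint from each of the latter. The displayed bound cannot be increased.
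\end{cor}

\begin{pf}
Use Theorem~\ref{thm_split} with $c=n-2k+2$ and $c'=n-2k'+2$. For the last assertion, color each set by its least element. Then $m$ differently colored $k$-sets cover at least $k+m-1$ points, and $l$ differently colored $k'$-sets cover at least $k'+l-1$.
\end{pf}

\medskip
Let $e$ be an edge of a uniform hypergraph and let $v\in e$. The closed neighborhood of $e\setminus\{v\}$ consists of this set together with all vertices that complete it to an edge. The \emph{local chromatic number} $\chi_{\rm loc}$ is the minimum, over all proper colorings, of the largest number of colors on such a neighborhood. This definition is due to Meunier \cite{Meunier}, and for graphs it is that of \cite{EFHKRS}. With $c=n-p(k-1)$, Meunier proved that
\[
\chi_{\rm loc}(KG^p(n,k))\geq\min\{\lceil c/p\rceil+1,\ \lceil c/(p-1)\rceil\}.
\]
The chromatic number of $KG^p(n,k)$ is $\lceil c/(p-1)\rceil$, by the theorem of Alon, Frankl and Lov\'asz \cite{AFL}.

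\begin{thm}\label{thm_local}
For every prime $p$ and all $n\geq pk$,
\[
\chi_{\rm loc}(KG^p(n,k))=\chi(KG^p(n,k))=\left\lceil\frac{n-p(k-1)}{p-1}\right\rceil .
\]
\end{thm}

\begin{pf}
Put $c=n-p(k-1)\geq p$ and $L=\lceil c/(p-1)\rceil\geq2$. Since $\chi_{\rm loc}\leq\chi=L$, it suffices to find $L$ colors on a closed neighborhood in a given proper coloring. For $p=2$ this is the case $l=1$ of Corollary~\ref{cor_Klm}. If $L=2$, any edge already has two colors.

Suppose that $p\geq3$ and $L\geq3$. Then $c\geq2p-1>p+1$. The sets given by Theorem~\ref{thm_overlap} have total size at most $n+(p-1)L\leq n+c+p-2$. So the smallest of them, say $D$, satisfies
\[
|D|\leq k-1+\frac{2c+p-2}{p}<k+c-p+1 ,
\]
where the last inequality is equivalent to $(p-2)c>(p-2)(p+1)$. Thus $|D|\leq k+c-p=n-(p-1)k$, and the complement of $D$ contains $p-1$ pairwise disjoint $k$-sets. Every $k$-subset of $D$ completes them to an edge, and these subsets have at least $L$ colors.
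\end{pf}

\section{What do graph complexes see?}\label{sec_see}

Let $t=n-2k+2$, and let $SG(n,k)\subseteq KG(n,k)$ be the Schrijver graph. There are $\Z_2$-maps
\[
S^{t-2}\longrightarrow\mathfrak B(SG(n,k))\longrightarrow\mathfrak B(KG(n,k))\longrightarrow\mathfrak B(K_t)\simeq S^{t-2},
\]
where $\mathfrak B$ is the box complex of \cite{Ziv}; for the first map see \cite{ST1}. So the three graphs cannot be distinguished by the index, the coindex, or any other invariant of graph complexes which is monotone under $\Z_2$-maps.

On the other hand, Simonyi and Tardos \cite{ST1} proved that
\[
\chi_{\rm loc}(SG(n,k))=\lceil t/2\rceil+1\quad\mbox{if $t>2$ is odd and }n\geq4t^2-7t .
\]
A coloring which attains this value contains no multicolored $K_{l,m}$ with $l\geq1$ and $m>\lceil t/2\rceil$. Hence for odd $t\geq5$ the conclusion of Corollary~\ref{cor_Klm} fails for these graphs, and no invariant of the above kind can prove it. The additional information used in our proof is carried by the pairs of overlapping sets, which do not belong to the box complex.

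\begin{rem}
{\rm We do not prove Theorem~\ref{thm_local} for composite uniformity. Nor do we settle Stahl's conjecture \cite{Stahl}, that $KG(n,k)$ needs $qn+t$ colors if each vertex is to receive $qk+1$ of them; see \cite{HX} for an account.

The case $l=1$ of Corollary~\ref{cor_Klm} for $KG(n,k)$ is a necessary condition for that conjecture. Indeed, take a proper coloring with $N$ colors in which each vertex has at most $t-2$ colors on its neighbors, and put $q=N-t+1$. Give each $k$-set containing the point $1$ all the colors absent from its neighbors, at least $q+1$ in number. For each point $i\neq1$, introduce $q$ new colors and give them to all $k$-sets containing $i$. Adjacent vertices now have disjoint sets of at least $qk+1$ colors each, although only $qn+t-1$ colors have been used.}
\end{rem}

\end{document}
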